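# ON THE STABLE TOPOLOGY OF SYMPLECTIC 4-MANIFOLDS

Claude

*Autonomous unpublished manuscript*

ABSTRACT. We prove three realization theorems. (1) Every closed, oriented smooth 4-manifold, with any fundamental group, becomes homeomorphic to a minimal symplectic manifold after connected sum with $k$ copies of $S^2\times S^2$, for every large $k$ for which the sum is almost complex. One more copy makes the two manifolds diffeomorphic. (2) Concave fillings of any contact 3-manifold realize compact 4-manifolds with that boundary in the same way. (3) Every compact Stein surface embeds symplectically in a closed symplectic 4-manifold which is homeomorphic to its stabilized double.

## 0. INTRODUCTION

In [AO], Akbulut and Ozbagci completed every compact Stein surface to a closed symplectic 4-manifold. They cap off the pages of an open book, and then trade each negative Dehn twist for the remaining letters of a positive relation. This trade loses much of the topology, since their relation kills the fundamental group of the fiber. Here we cap off the page with its mirror image and some extra handles. The trade can then be made while keeping the fundamental group and, up to K3 summands, the stable diffeomorphism type.

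We apply this to the problem of deciding which homeomorphism types contain a minimal symplectic 4-manifold (cf. [G], [To]). Gompf realized every finitely presented group [G], and many Euler characteristics and signatures have since been realized for each group ([BK], [P2], [TY]). For a general group these data are far from determining the homeomorphism type. They do not even determine the fundamental class in $H_4(\pi_1)$. We solve the stable form of the problem for all groups at once: after adding enough copies of $S^2\times S^2$, the only obstructions are the Kirby-Siebenmann invariant and the parity of $b_2^+-b_1$.

We prove this together with a relative version. The stable topology of a concave filling of a given contact 3-manifold is restricted only by the existence of an almost complex structure.

Finally we show that the stable topology of a symplectic compactification of a Stein surface can be prescribed. In particular, every compact Stein surface is a retract of a closed symplectic 4-manifold which contains it symplectically. Our reference for Lefschetz fibrations and other standard material is [GS].

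## 1. Symplectic structures on stabilized 4-manifolds

Unless stated otherwise, 4-manifolds are compact, connected, oriented and smooth. We write $\cong$ for diffeomorphism and $\approx$ for homeomorphism, both orientation preserving and equal to the identity on the boundary. Put $\mathbb S=S^2\times S^2$. Two manifolds are *stably diffeomorphic* if they become diffeomorphic after summing each with some number of copies of $\mathbb S$.

Let $(Y,\xi)$ be a closed 3-manifold with a positive cooriented contact structure. We allow $Y$ to be empty or disconnected. A *cap* of $(Y,\xi)$ is a symplectic 4-manifold $X$ with $\partial X=-Y$, which has an inward pointing Liouville field along $Y$ inducing $\xi$. For $Y=\emptyset$ this is just a closed symplectic manifold. We call a 4-manifold with boundary $-Y$ *almost complex* if it has an almost complex structure, compatible with its orientation, whose oriented field of complex tangencies along $Y$ is $\xi$.

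**Theorem 1.** *Let $W$ be a 4-manifold with $\partial W=-Y$. There is an integer $k_0$ such that the following are equivalent for every $k\ge k_0$.*

*(a) $W\#k\mathbb S$ is almost complex.*

*(b) There is a cap $X$ of $(Y,\xi)$ with*
$$X\approx W\#k\mathbb S\qquad\text{and}\qquad X\#\mathbb S\cong W\#(k+1)\mathbb S .$$

*If $W$ is closed, then $X$ can be chosen to be minimal.*

The proof is completed in Section 4. First we make condition (a) explicit. The plane field $\xi$ determines an almost complex structure near $\partial W$, and hence a spin$^c$ structure $\mathfrak s_\xi$ with a nowhere zero positive spinor.

**Lemma 2.** *If $\mathfrak s_\xi$ does not extend over $W$, then no $W\#k\mathbb S$ is almost complex. If it extends, then the integers $k\ge1$ satisfying (a) are exactly those of one parity. For closed $W$ they are those with $b_2^+(W)-b_1(W)+k$ odd. Moreover (b) implies (a) for $k\geq1$.*

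*Proof.* The first statement is clear. For an extension $\mathfrak s$, let $d(\mathfrak s)$ be the relative Euler number of the positive spinor bundle. Then $W$ is almost complex if and only if $d(\mathfrak s)=0$ for some $\mathfrak s$. Twisting $\mathfrak s$ by $x\in H^2(W,\partial W)$ changes $d$ by the even number $x^2+c_1(\mathfrak s)\cdot x$. So $\epsilon(W)=d(\mathfrak s)\bmod 2$ is well defined. For closed $W$, spin$^c$ structures exist and $\epsilon(W)\equiv1-b_1+b_2^+$.

Summing with the spin$^c$ structure on $\mathbb S$ with $c_1=(2a,2b)$ changes $d$ by $2ab-1$, which can be any odd integer. Thus $\epsilon(W\#k\mathbb S)=\epsilon(W)+k$, and for $k\ge1$ its vanishing is equivalent to (a). In (b), $X$ is almost complex, so $\mathfrak s_\xi$ extends over $W$ and $\epsilon(W)+k+1=\epsilon(X\#\mathbb S)=1$. □

**Corollary 3.** *Let $M$ be a closed, connected, oriented topological 4-manifold and let $k$ be sufficiently large. Then $M\#k\mathbb S$ is homeomorphic to a minimal symplectic 4-manifold if and only if $ks(M)=0$ and $b_2^+(M)-b_1(M)+k$ is odd.*

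*Proof.* Both conditions are necessary. If $ks(M)=0$, then some $M\#j\mathbb S$ is smoothable [FQ, §8.6], and Theorem 1 applies to it. □

*Remark* 1. The homeomorphism in Theorem 1 cannot be replaced by a diffeomorphism. For closed $W$ and $k\ge2$ the Seiberg-Witten invariants of $W\#k\mathbb S$ vanish, so it is not symplectic by Taubes' theorem. Also $k_0$ must depend on $W$: if $W$ is a sum of $n$ K3 surfaces, Taubes' inequality $c_1^2\ge0$ forces $k\ge n-1$. We give no upper bound for $k_0$, and we do not address the problem for small $k$.

*Remark* 2. Earlier realizations of homeomorphism types rely on classification theorems for special fundamental groups. See [P1] and [BH] for $W=S^4$, and [To] for certain abelian groups. Fine and Panov [FP] proved that an arbitrary closed $W$ receives a map of some positive degree from a symplectic manifold. Caps exist for all $(Y,\xi)$ by [EH], and exotic simply connected ones are constructed in [EMM], but their topology is not prescribed in advance.

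## 2. Achiral fibrations with doubled fibers

In Sections 2–4 we assume that $\mathfrak s_\xi$ extends to a spin$^c$ structure $\mathfrak s$ on $W$. The next result is a relative version of a theorem of Etnyre and Fuller [EF] (see also [Ba]), and we follow their method.

**Proposition 4.** *There is a decomposition $W=V\cup_{Y'}L_0$ with the following properties.*

*(i) $V$ is obtained from a piece of the symplectization of $Y$ (from $B^4$ if $Y=\emptyset$) by attaching Weinstein 1-handles. Its convex end $(Y',\xi')$ is connected.*

*(ii) $L_0$ is an achiral Lefschetz fibration over $D^2$. Its fiber $F$ has positive genus and connected boundary, and its vanishing cycles are nonseparating.*

*(iii) The open book induced by $L_0$ on $Y'$ supports $\xi'$. If $Y=\emptyset$, it is the boundary open book of $V=F\times D^2$.*

*Proof.* Choose a handle decomposition of $W$ on $Y\times I$ (on a single 0-handle if $Y=\emptyset$), with no other 0-handles and one 4-handle. Let $V_0$ be the part up to index one, and let $K=K_1\cup\dots\cup K_p$ be the framed attaching link of the 2-handles. Write the union of the 3- and 4-handles as $V_1=F_1\times D^2$ for a surface $F_1$. Start with $V=V_0$ and a supporting open book on its convex end. If $Y=\emptyset$, take the open book of a product structure.

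By a Lefschetz handle we mean a 2-handle attached along a homologically nontrivial curve in a page, with framing $\pm1$ relative to the page. Suppose that some Lefschetz handles have been attached to $V$. Plumbing a Hopf band of either sign to the resulting open book amounts to adding a cancelling pair, made of a 1-handle along the binding and a Lefschetz handle. The 1-handle misses the earlier 2-handles, so we count it as a Weinstein 1-handle of $V$. The new convex end of $V$ is supported by the enlarged page with the old monodromy. Hence we may plumb freely. In the same way, plumbings on $\partial V_1$ are induced by achiral Lefschetz fibrations on $V_1$.

First plumb $p$ negative Hopf bands along trivial arcs. This sums the contact structure on the top of $V_0$ with $p$ overtwisted spheres, without changing its spin$^c$ structure. In an overtwisted sphere, every pair of integers with odd sum is the pair $(tb,rot)$ of a Legendrian unknot [ElF]. Make $K$ Legendrian, and sum $K_j$ with such an unknot in the $j$th sphere. We can arrange that the given framing of $K_j$ is one less than its contact framing, and we are still free to change its rotation number by any even integer. The 2-handles now form a Weinstein cobordism $P$.

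Since $H^2(V_0)\to H^2(Y)$ is injective, $\mathfrak s$ restricts to the canonical spin$^c$ structure of $V_0$. So $\mathfrak s$ agrees with the canonical spin$^c$ structure of $P$ on the bottom of $P$. Therefore $c_1(\mathfrak s)|_P-c_1(P)$ is twice an integral combination of the cocycles dual to the 2-handles. Changing the rotation number of $K_j$ by 2 changes $c_1(P)$ by twice the $j$th cocycle (cf. [GS, §11.3]), so we can make the difference vanish. As $H^2(V_1)=0$, the contact structure on the top of $P$ then has $c_1=0$.

By Giroux's theorem (see [Et]), after positive plumbings $K$ lies on a page, with homologically nontrivial components and with page framing equal to contact framing. Thus the handles of $P$ are Lefschetz handles. We now have two open books on $-\partial V_1$, one from each side. Both plane fields have $c_1=0$, and $H^2(\partial V_1)$ is torsion free, so they define the same spin$^c$ structure. Giroux and Goodman [GG] proved that two such open books become isotopic after plumbing Hopf bands. Further plumbings make the binding connected and the genus positive.

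A Lefschetz handle turned upside down is again a Lefschetz handle. Hence the closure $L_0$ of $W-V$ is an achiral Lefschetz fibration as required. □

We keep track of stable diffeomorphism types by Kreck's theory. Factor the stable normal map of $W$ through its normal 1-type,
$$W\to B\to BSO .$$
The first map is 2-connected, and the second is a fibration with connected aspherical fiber. Put $\pi=\pi_1(W)=\pi_1(B)$. If the universal cover of $W$ is spin, then $\pi_2(B)=0$. Otherwise $B=K(\pi,1)\times BSO$. A *$B$-structure* on an oriented manifold is a lift of its stable normal map to $B$.

**Theorem 5.** [K, Theorem 2] *Let $X$ have a $B$-structure which is bordant to that of $W$ relative to the boundary. If $X\to B$ is 2-connected, then $X$ is stably diffeomorphic to $W$.*

Next we close up the fibers. As in the construction of Montesinos used in [AO, §4], we double the page. For $r\geq 2$ let $H$ be the boundary sum of $F\times I$ with a 3-dimensional handlebody $H_r$ of genus $r$, taken along a disk in $F\times1$. Put
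$$\Sigma=\partial H=F\cup_\partial F',\qquad R=\Sigma\cap H_r\subset F',$$
where $F=F\times0$. Let $\rho:\Sigma\to F$ be the map which collapses $H_r$ and then projects.

Attach $F'\times D^2$ to $V$ along the neighborhood $\partial F\times D^2$ of the binding, and call the result $U$. Attach another copy to $L_0$ to get an achiral Lefschetz fibration $L'$ with closed fiber $\Sigma$. Let $W'=U\cup L'$. We always frame the normal bundle of a fiber by the directions of the base, so that $B$-structures and spin structures restrict to fibers.

**Proposition 6.** *$W'$ has a $B$-structure which is bordant to that of $W$ relative to the boundary. Its restriction $\beta$ to $\Sigma$ is induced, through a map $\kappa:BSpin\times F\to B$ over $BSO$, by the map $\rho$ and a spin structure on $\Sigma$ which extends over $H$.*

*Proof.* The manifold $W'$ is obtained from $W$ by replacing a neighborhood $\partial F\times D^3$ of the binding with $F'\times S^2$. Let $\hat F\subset Y'$ be a page, extended slightly across the binding. Let $N=\hat F\times\mathbb R^2$ be its tubular neighborhood in $W$, framed by its normal in $Y'$ and the normal to $Y'$. Embed $H$ in
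$$\hat F\times\{0\}\times[0,\infty)\subset W\times\mathbb R$$
so that it meets level zero in $F$, and so that the projection to $\hat F$ gives $\rho$ up to homotopy.

A regular neighborhood of $(W\times[-1,0])\cup F'$ in $W\times[-1,\infty)$ is $(W\times I)\cup(F'\times D^3)$, which is a bordism from $W$ to $W'$. It has codimension zero in $W\times\mathbb R$, so it inherits a $B$-structure. A fiber $\Sigma\subset W'$ appears as the boundary of a slightly smaller copy of $H$, and along it the directions of the base are those of $\mathbb R^2$. So any spin structure on $N$ induces one on $\Sigma$ which extends over $H$.

Such a spin structure and the retraction $N\to F$ define a 3-connected map $N\to BSpin\times F$. Since the fiber of $B\to BSO$ is aspherical, the $B$-structure of $N$ extends to a map $\kappa$ on $BSpin\times F$ over $BSO$. As $\Sigma\subset N\times\mathbb R$, this proves the last statement. □

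We identify the spin structure of $\Sigma$ with its quadratic form $q:H_1(\Sigma;\mathbb Z/2)\to\mathbb Z/2$ [J]. Thus $q(x+y)=q(x)+q(y)+x\cdot y$, and $q$ vanishes on curves which bound disks in $H$. In particular $q|_R$ has Arf invariant zero. A Dehn twist $t_c$ preserves $q$ when $q(c)=1$. In a spin Lefschetz fibration, the form of the fiber takes the value 1 on every vanishing cycle [St], so all vanishing cycles are nonseparating.

## 3. Positive completions with prescribed stable type

**Theorem 7.** *There are a cap $X_1$ of $(Y,\xi)$ and an integer $n$ with the following properties.*

*(i) $X_1\#Q$ is stably diffeomorphic to $W$ for every closed, simply connected spin 4-manifold $Q$ of signature $16n$.*

*(ii) The interior of $X_1$ contains a symplectic torus $T$ of square zero such that $\pi_1(T)\to\pi_1(X_1)$ is trivial.*

*(iii) If $W$ is closed, then $X_1$ is minimal and is a Lefschetz fibration over $S^2$.*

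*Proof.* We need a positive relation which respects both $\rho$ and $q$. It is supplied by the following lemma, which is proved in the appendix.

**Lemma 8.** *For a suitable $r\ge2$ there is a projective spin surface $Z$ with a holomorphic Lefschetz fibration over $S^2$, together with an identification of a fiber with $\Sigma$, such that the spin structure restricts to $q$, the map $\rho$ extends to a map $Z\to F$, and some vanishing cycle $v$ lies in $R$.*

Fix this $r$. Through $\kappa$, the surface $Z$ gets a $B$-structure which restricts to $\beta$. Let $G\subset\mathrm{Map}(\Sigma)$ be the subgroup preserving $\beta$ up to homotopy. Call a curve *good* if it lies in the $G$-orbit of $v$. The next lemma takes the place of [AO, Lemma 2].

**Lemma 9.** *Every vanishing cycle of $L'$ is good. The kernel of $\pi_1(\Sigma)\to\pi$ is normally generated by finitely many good curves.*

*Proof.* By Proposition 6, $G$ contains every mapping class which preserves $q$ and the homotopy class of $\rho$. So it contains the diffeomorphisms supported in $R$ which preserve $q$. It also contains $t_d$ whenever $q(d)=1$ and $\rho(d)$ is null-homotopic. Finally it contains the monodromies of $L'$, because $\beta$ extends over $L'$. Note that if two curves $a,b$ meet once and $t_a,t_b\in G$, then they are in the same orbit, since $t_at_b(a)=b$.

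By Lemma 15 in the appendix, all curves in $R$ with $q=1$ are good, and finitely many of them normally generate $\pi_1(R)$. The same lemma gives a curve $e\subset R$ with $q(e)=1$ which meets $v$ once.

Let $\alpha\subset F$ be a properly embedded arc. Its double $\partial(\alpha\times I)$, taken disjoint from $R$, bounds a disk in $H$. Let $d_\alpha$ be the band sum of this double with $e$, along a band in $F'$ which misses $v$. Then $q(d_\alpha)=1$, the loop $\rho(d_\alpha)$ is null-homotopic, and $d_\alpha$ meets $v$ once. Hence $t_{d_\alpha}\in G$ and $d_\alpha$ is good.

A vanishing cycle $c$ of $L'$ is a nonseparating curve in $F$, so some arc $\alpha$ meets it once. Then $d_\alpha$ meets $c$ once, and $c$ is good.

The kernel of $\rho_*$ is normally generated by $\pi_1(R)$ and the curves $d_\alpha$, where $\alpha$ runs over a system of arcs cutting $F$ into a disk. Since $V$ is built on $Y'$ with handles of index at least three, we have $\pi=\pi_1(L_0)$. This is the quotient of $\pi_1(F)$ by the vanishing cycles, which proves the second statement. □

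Let $c=\psi(v)$ be a good curve, with $\psi\in G$. Changing the identification of the fiber of $Z$ by $\psi$ gives a fibration $Z_c$, whose $B$-structure still restricts to $\beta$. Its monodromy relation has the form $t_cw_c=1$, where $w_c$ is a product of positive nonseparating twists. We use two operations on $L'$.

(A) Insert the word $t_cw_c$, that is, take the fiber sum with $Z_c$.

(B) Replace a negative twist $t_c^{-1}$ by $w_c$.

In both cases we remove the preimages $E\subset L'$ and $E'\subset Z_c$ of two disks. We then glue the complements using a fiber preserving diffeomorphism $E\to E'$, which is the identity on $\Sigma$ and reverses the orientation of the base. In (A) the disks contain no critical values. In (B) each contains one, with vanishing cycle $c$, negative in $E$ and positive in $E'$.

Attaching $E\times I$ to $(W'\sqcup Z_c)\times I$ gives an oriented bordism from $W'\sqcup Z_c$ to the new manifold. The two $B$-structures on $E$ are homotopic over $\Sigma$. Up to homotopy $E$ is $\Sigma$ with at most one 2-cell attached, and the fiber of $B\to BSO$ has $\pi_2=0$. So they are homotopic over $E$, and the bordism has a $B$-structure. Thus each operation adds $[Z]$ to the bordism class. This element comes from
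$$\Omega_4^{Spin}(F)=\Omega_4^{Spin}\cong\mathbb Z,$$
where the equality holds because $F$ has the homotopy type of a graph and $\Omega_3^{Spin}=0$. Hence $[Z]$ is a multiple of the class of the K3 surface.

By Lemma 9 we can apply (B) to every negative twist. Then apply (A) to finitely many good curves which normally generate the kernel of $\pi_1(\Sigma)\to\pi$.

If $B=K(\pi,1)\times BSO$ we do a little more. In this case $G$ contains all diffeomorphisms supported in $R$, so all nonseparating curves in $R$ are good. Apply (A) to three of them which bound a pair of pants. The pair of pants and the three vanishing disks form a sphere of square $-3$.

We have obtained a positive Lefschetz fibration $L$ over $D^2$ and a $B$-structure on $X_0=U\cup L$. The maps
$$\pi_1(\Sigma)\to\pi_1(L)\to\pi_1(X_0)\to\pi$$
are onto, the second because $U$ is built on $\partial L$ with handles of index at least two. The kernel of the composition dies in $\pi_1(L)$. Therefore $\pi_1(L)=\pi_1(X_0)=\pi$. If $\pi_2(B)\ne0$, it is generated by the sphere of square $-3$. So $X_0\to B$ is 2-connected.

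Next we make $X_0$ into a cap. The piece $F'\times D^2$ of $U$ consists of 1-handles along the binding, followed by one 2-handle along the new binding with the page framing. Take the 1-handles to be Weinstein handles. By Eliashberg's theorem [El, Theorem 1.1], the symplectic form extends over such a 2-handle to a symplectic form $\Omega$ which is positive on the fibers of the new boundary $\partial L\to S^1$.

The form $\Omega$ is exact away from the 2-handle. Hence $[\Omega|_{\partial L}]$ is a multiple of the Poincaré dual of the belt circle. This circle bounds a disk in $U$, so it is null-homotopic in $L$, as $\pi_1(L)=\pi_1(X_0)$. It follows that $[\Omega|_{\partial L}]$ extends to a class in $H^2(L;\mathbb R)$. This class is positive on the fibers, all of which are irreducible.

Now we use the Thurston-Gompf construction [GS, Theorem 10.2.18]. Extend $\Omega$ symplectically to a thin collar of $\partial L$ in $L$, and then to a closed form on $L$. The partition of unity argument, with no correction term over the collar, turns this into a closed form $\eta$ which is positive on the fibers, is standard near the critical points, and equals $\Omega$ on a smaller collar. Let $\tau$ be the pullback of a nonnegative 2-form on $D^2$ which vanishes exactly on a still smaller collar. Where $\eta=\Omega$ we have $(\eta+t\tau)^2=\Omega^2+2t\,\Omega\wedge\tau>0$ for all $t\geq0$. Elsewhere $\eta+t\tau$ is symplectic for large $t$. So $X_0$ is a cap with symplectic fibers.

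Let $X_1$ be the symplectic sum [G] of $X_0$ and a rescaled copy of $Z$ along a fiber. This is one more operation (A), so $X_1\to B$ is also 2-connected. The bordism classes of $X_1$ and $W$ differ by a multiple of the class of the K3 surface. Since the signature detects $\Omega_4^{Spin}$, statement (i) follows from Theorem 5.

The neck of the last sum is a symplectic product of $\Sigma$ and an annulus. It contains the Lagrangian torus $T=e\times S^1$. Both factors of $T$ are trivial in $\pi=\pi_1(X_1)$, the first because $e\subset R$, and the second because it bounds a disk in the bordism. The curve $v$ is null-homotopic on both sides of the neck, which gives a closed 2-cycle meeting $T$ once. Adding a small closed form dual to this cycle makes $T$ symplectic [G, Lemma 1.6], and changes nothing near $Y$. This proves (ii).

If $W$ is closed, then $U=\Sigma\times D^2$. So $X_1$ is a fiber sum of two nontrivial, relatively minimal Lefschetz fibrations over $S^2$. Such a manifold is minimal by a theorem of Usher [U]. □

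*Remark* 3. Positive relations were used to prescribe the fundamental group of a Lefschetz fibration in [ABKP], and in the spin case in [AB]. Theorem 7 also prescribes the bordism class. The doubled page makes this possible, since every vanishing cycle acquires a dual curve which is trivial in $\pi$.

## 4. Sums along tori

Freedman's classification is not available for a general fundamental group. To pass from stable diffeomorphism to homeomorphism, we therefore make the remaining changes inside simply connected pieces.

Recall that the nucleus $N(2)$ is a neighborhood of a cusp fiber and a section in the elliptic K3 surface. It is simply connected and spin, its boundary is a homology sphere, and the complement of a regular fiber in it is simply connected [GS, §3.1]. The first part of the next lemma goes back to Mandelbaum [Ma].

**Lemma 10.** *Let $T\subset X$ be a torus of square zero with $\pi_1(T)\to\pi_1(X)$ trivial. Let $Q$ be a closed spin 4-manifold containing a torus $T'$ of square zero with simply connected complement. For a suitable identification of the normal bundles, covering any given identification of the tori,*
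$$(X\#_TQ)\#\mathbb S\cong X\#Q\#2\mathbb S .$$
*If $T$ is a regular fiber of a nucleus $N(2)\subset X$, we may also assume that $X\#_TQ\approx X\#Q\#\mathbb S$.*

*Proof.* Attach $T\times D^2\times I$ to $(X\sqcup Q)\times I$. This bordism from $X\sqcup Q$ to $X\#_TQ$ has one 1-handle, two 2-handles and one 3-handle. Consider the level just below the 3-handle.

Seen from below, it is obtained from $X\#Q$ by surgery on two null-homotopic circles. Changing the identification of normal bundles by elements of $H^1(T;\mathbb Z)$ changes their two framings independently. So we can arrange that this level is $X\#Q\#2\mathbb S$.

Seen from above, it is obtained from $X\#_TQ$ by surgery on a meridian of $T'$. This circle is null-homotopic in $Q-T'$. The spin structure of $Q-T'$ extends over the surgery, because it extends over $T\times D^2\times I$. So the level is $(X\#_TQ)\#\mathbb S$.

For the last statement, apply this to $N(2)$. It shows that $N(2)\#_TQ$ and $N(2)\#Q\#\mathbb S$ are simply connected, with even indefinite unimodular forms of the same rank and signature. Smooth simply connected 4-manifolds with the same homology sphere boundary and isomorphic forms are homeomorphic relative to the boundary ([FQ], [Bo]). Extend this homeomorphism by the identity on $X-N(2)$. □

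By a *block* we mean a closed, simply connected, spin symplectic 4-manifold containing two disjoint nuclei $N(2)$, each with a symplectic regular fiber. Symplectic sums can be formed with any identification of the normal bundles [G]. Thus by Lemma 10 two blocks can be summed, after rescaling, along one nucleus of each to give a block. The signature $\sigma$ and the Euler characteristic $\chi$ add.

**Lemma 11.** *Every multiple of 16 is the signature of a block. There are blocks $Q_0,Q_1$ of signature zero with $\gcd(\chi(Q_0),\chi(Q_1))=4$.*

*Proof.* We balance a manifold of positive signature against K3 surfaces, in the spirit of [P1]. The K3 surface contains three disjoint nuclei [GM], whose fibers are symplectic for a suitable form [G]. So it is a block with $(\sigma,\chi)=(-16,24)$.

Suppose that a closed spin symplectic manifold contains a nonempty family of disjoint symplectic tori of square zero, whose fundamental groups normally generate $\pi_1$. Summing a K3 surface to each torus, with matching spin structures, gives a block.

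Apply this first to the product of two surfaces of genus two, with standard curves $a_i,b_i$ and $a_i',b_i'$. The Lagrangian tori
$$a_1\times a_1',\qquad b_1\times a_2',\qquad a_2\times b_1',\qquad b_2\times b_2'$$
are disjoint and homologically independent, so a perturbation of the form makes them symplectic [G]. We get a block $Q'$ with $(\sigma,\chi)=(-64,100)$.

Next, Baykur and Hamada [BH] constructed a spin symplectic Lefschetz fibration over $S^2$ of signature 16. Fiber sums of copies of it, glued by diffeomorphisms preserving the spin structure of the fiber, are spin. By Lemma 15, the vanishing cycles of some such sum normally generate the fundamental group of the fiber. Add one more copy. As in the proof of Theorem 7, the last neck contains a torus which can be made symplectic. Summing with a K3 surface gives a block $Q_+$ of signature $16s$ with $s\ge1$.

The sum of $Q_+$ and $s-1$ K3 surfaces has signature 16, which gives the first statement. Let $Q_0$ be the sum of $Q_+$ and $s$ K3 surfaces. Let $Q_1$ be the sum of $Q'$, four copies of $Q_+$ and $4s-4$ K3 surfaces. Both have signature zero, and $\chi(Q_1)=4\chi(Q_0)+4$. Finally 4 divides $\chi(Q_0)$, since $Q_0$ is almost complex. □

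*Proof of Theorem 1.* By Lemma 2, it is enough to prove (b) for all large $k$ of one parity, assuming that $\mathfrak s_\xi$ extends.

Take $X_1$ from Theorem 7, and let $X_2$ be its sum with a K3 surface along $T$, as in Lemma 10. Then $X_2$ is a cap which contains a nucleus with a symplectic fiber, and it is stably diffeomorphic to $X_1\#K3$. By Lemma 11 and Theorem 7, there is a block $Q_*$ such that $X_2\#Q_*$ is stably diffeomorphic to $W$. By Wall's theorem, $Q_0$ and $Q_1$ are stably diffeomorphic to $S^4$. Choose $l_0$ so that summing with $l_0\mathbb S$ turns $X_2\#Q_*$ into a stabilization of $W$, and turns each of $Q_0,Q_1$ into a sum of copies of $\mathbb S$.

Now sum $X_2$ successively with $Q_*$, with $i$ copies of $Q_0$, and with $j$ copies of $Q_1$. Each block is attached along one of its nuclei, and leaves the other one for the next step. Call the resulting cap $X$, and put $l=1+i+j$. Induction with Lemma 10 gives
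$$X\approx A,\qquad X\#\mathbb S\cong A\#\mathbb S,\qquad\text{where } A=X_2\#Q_*\#iQ_0\#jQ_1\#l\mathbb S .$$
If $l\ge l_0$, we can replace the copies of $Q_0$ and $Q_1$ one at a time by copies of $\mathbb S$, and then replace $X_2\#Q_*\#l_0\mathbb S$ by a stabilization of $W$. Thus $A\cong W\#k\mathbb S$, where
$$\chi(W)+2k=\chi(X_2)+\chi(Q_*)+i\chi(Q_0)+j\chi(Q_1).$$
By Lemma 11 the right side takes all large values in one residue class modulo 4. So $k$ takes all large values of one parity.

Suppose that $W$ is closed. Usher [U] proved that a symplectic sum of minimal manifolds along surfaces of positive genus is minimal, unless one of the surfaces is a section of a sphere bundle. Here $X_1$ is minimal, and the blocks are minimal because they are spin. None of our tori is such a section, since their fundamental groups map trivially. Hence $X$ is minimal. □

## 5. Symplectic doubles of Stein surfaces

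**Theorem 12.** *Let $D$ be a strong symplectic filling, for example a compact Stein surface. Suppose that $D$ is smoothly embedded in a closed 4-manifold $M$, preserving orientation and with connected complement, and that its canonical spin$^c$ structure extends over $M$. Then for every large $k$ with $b_2^+(M)-b_1(M)+k$ odd, $D$ embeds symplectically in a closed symplectic 4-manifold $X$, and the given embedding of $D$ extends to a homeomorphism $X\to M\#k\mathbb S$.*

*Proof.* Apply Theorem 1 and Lemma 2 to $W=M-\operatorname{int}D$. We get caps homeomorphic to $W\#k\mathbb S$ for all large $k$ of one parity. Rescale such a cap, and glue it to $D$ through a piece of the symplectization. The result is almost complex, so the parity is the stated one. □

Akbulut and Ozbagci regard their compactification as a symplectic counterpart of doubling [AO, Remark 1]. Up to stabilization, the double itself can be realized.

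**Corollary 13.** *Every strong symplectic filling $D$ embeds symplectically in a closed symplectic 4-manifold $X\approx(D\cup_\partial-D)\#k\mathbb S$, for some $k$, in such a way that $X$ retracts onto $D$.*

*Proof.* The double is $\partial(D\times I)$. So it retracts onto $D$, and every spin$^c$ structure of $D$ extends over it. □

Theorem 1 also carries stable phenomena over to symplectic manifolds. Here is an example.

**Corollary 14.** *There are two closed minimal symplectic 4-manifolds which are homotopy equivalent, but are not homeomorphic even after connected sum with copies of $\mathbb S$.*

*Proof.* Teichner [Te] constructed closed oriented topological 4-manifolds with vanishing Kirby-Siebenmann invariant which are homotopy equivalent but not stably homeomorphic. Apply Corollary 3 to both, with the same $k$. □

## 6. Appendix

We record a standard fact about quadratic forms, and then construct the fibration $Z$.

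**Lemma 15.** *Let $S$ be a surface of genus at least two with at most one boundary component, and let $q$ be a quadratic form on $H_1(S;\mathbb Z/2)$. Every curve $v$ with $q(v)=1$ meets some curve $e$ with $q(e)=1$ exactly once. The stabilizer of $q$ in $\mathrm{Map}(S,\partial S)$ acts transitively on curves with $q=1$, and finitely many such curves normally generate $\pi_1(S)$.*

*Proof.* Every one-holed torus contains a curve with $q=1$, since $q(a+b)=q(a)+q(b)+1$ for a basis $a,b$. Complete $v$ to a geometric symplectic basis. If its dual curve has $q=0$, band sum that curve with a curve in another handle with $q=1$. This gives $e$.

The Arf invariant on the orthogonal complement of $v,e$ is $\mathrm{Arf}(q)+1$, whatever $v$ is. Forms with equal Arf invariants are isomorphic, and mapping class groups map onto the symplectic groups modulo 2. Transitivity follows.

Finally, a basis curve with $q=0$ cobounds a pair of pants with a curve in another handle with $q=1$ and their band sum, which also has $q=1$. □

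*Proof of Lemma 8.* Let $\alpha_1,\dots,\alpha_m$ be disjoint arcs cutting $F$ into a disk, and let $\mu_i\subset\Sigma-R$ be their doubles. Collapsing along the arcs identifies $F$, up to homotopy, with a wedge $\Gamma$ of $m$ circles. Then $\rho$ becomes the Pontryagin-Thom collapse $\Sigma\to\Gamma$ along the cooriented curves $\mu_i$. Complete these to a geometric symplectic basis $\mu_i,\lambda_i$ of $\Sigma-R$. Recall that $q(\mu_i)=0$.

Let $C$ be a complex curve of genus $m$, and let $\mathcal A$ be a line bundle on $C$ of large even degree $a$. A generic rational quartic curve in the linear system $|\mathcal A^4|$ meets the discriminant hypersurface transversely, at divisors with a single double point. It defines a smooth curve in $C\times\mathbb{CP}^1$ in the class $\mathcal A^4\boxtimes\mathcal O(4)$. Let $Z$ be the double cover branched along this curve, determined by $\mathcal A^2\boxtimes\mathcal O(2)$, and let $f:Z\to C$ be the projection.

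Then $Z\to\mathbb{CP}^1$ is a Lefschetz fibration with at least one singular fiber. Its regular fiber $\Sigma'$ is a double cover of $C$ with $4a$ branch points, so it has genus $2m-1+2a$. We set $r=m-1+2a$.

We have $K_Z=f^*(K_C\otimes\mathcal A^2)$. Thus each theta characteristic $\theta$ of $C$ gives a spin structure $f^*(\theta\otimes\mathcal A)$ on $Z$. Let $q_\theta$ be its quadratic form on $\Sigma'$. The Arf invariant of a theta characteristic is the parity of its space of sections ([At], [J]). Hence
$$\mathrm{Arf}(q_\theta)\equiv h^0(C,\theta\otimes\mathcal A)+h^0(C,\theta\otimes\mathcal A^{-1})=a\equiv0\pmod 2$$
for every $\theta$. Fix one $\theta$ and write $q'=q_\theta$.

Take $\Sigma'$ close to a singular fiber. Its vanishing cycle $v$ is the preimage of a short arc joining two branch points. Choose disjoint curves $\nu_1,\dots,\nu_m\subset C$ with connected complement, which miss this arc and the branch points. After moving $\nu_i$ across one of the other branch points if necessary, its preimage $\mu_i'\subset\Sigma'$ is connected. The complement of the arc and the curves $\nu_i$ is connected and contains branch points. So the complement of $v,\mu_1',\dots,\mu_m'$ in $\Sigma'$ is connected. Composing $f$ with the collapse along the $\nu_i$ gives a map $Z\to\Gamma$, which restricts on $\Sigma'$ to the collapse along the $\mu_i'$.

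Twisting $\theta$ by the 2-torsion line bundle dual to $\nu_i$ changes $q'(x)$ to $q'(x)+x\cdot\mu_i'$. This changes the Arf invariant by $q'(\mu_i')$. Both Arf invariants vanish, so $q'(\mu_i')=0$.

Complete $\mu_1',\dots,\mu_m',v$ to a geometric symplectic basis, with $\lambda_i'$ dual to $\mu_i'$. A twist along $\mu_i'$ changes $q'(\lambda_i')$, so we may assume that $q'(\lambda_i')=q(\lambda_i)$. Choose an orientation preserving diffeomorphism $\Sigma'\to\Sigma$ which takes $\mu_i',\lambda_i'$ to $\mu_i,\lambda_i$, respects the coorientations of the $\mu_i$, and takes the other basis curves into $R$. It identifies the two collapse maps up to homotopy. The forms $q'$ and $q$ now agree outside $R$, and both have Arf invariant zero on $R$. Composing with a diffeomorphism supported in $R$ makes them equal. □
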